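# Global regularity for the Yang–Mills–Higgs system in 4+1 dimensions. The energy threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hyperbolic Yang–Mills–Higgs system on $\mathbb R^{1+4}$, for any compact gauge group, any representation, and any nonnegative invariant potential of degree at most four. We prove that a smooth solution can break down only by bubbling off a Yang–Mills soliton. Consequently, topologically trivial smooth data with less than twice the ground state energy have global smooth solutions. For scale invariant potentials these solutions also scatter.

## 1. Introduction

Let $G$ be a compact Lie group, whose Lie algebra $\mathfrak g$ carries an invariant inner product, and let $V$ be a finite dimensional orthogonal representation of $G$. For $v,w\in V$ define $v\times w\in\mathfrak g$ by $\langle v\times w,a\rangle=\langle av,w\rangle$. Fix a $G$-invariant polynomial $W\ge0$ on $V$ of degree at most four. We call $W$ *homogeneous* if it is a quartic form, possibly zero.

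On $\mathbb R^{1+4}$, with the metric $m=\operatorname{diag}(-1,1,1,1,1)$, consider a connection $\mathbf D_\alpha=\partial_\alpha+A_\alpha$ with curvature $F_{\alpha\beta}$, and a $V$-valued field $\phi$. The Lagrangian
$$\mathcal L=\tfrac14\langle F_{\alpha\beta},F^{\alpha\beta}\rangle+\tfrac12\langle\mathbf D_\alpha\phi,\mathbf D^\alpha\phi\rangle+W(\phi)$$
leads to the *Yang–Mills–Higgs system*
$$\mathbf D^\alpha F_{\alpha\beta}=\phi\times\mathbf D_\beta\phi,\qquad \mathbf D^\alpha\mathbf D_\alpha\phi=\nabla W(\phi).\tag{1.1}$$
Initial data consist of $(A_j,F_{0j},\phi,\mathbf D_0\phi)$, subject to the Gauss law, which is the first equation with $\beta=0$. The standard example is $W=(|\phi|^2-1)^2$. Another is $V=\mathfrak g^k$ with $W=\frac12\sum_{a<b}|[\phi_a,\phi_b]|^2$, which describes Yang–Mills fields on $\mathbb R^{1+4+k}$ that are independent of $k$ of the variables.

The tensor
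$$T_{\alpha\beta}=\langle F_{\alpha\gamma},F_\beta{}^\gamma\rangle+\langle\mathbf D_\alpha\phi,\mathbf D_\beta\phi\rangle-m_{\alpha\beta}\mathcal L$$
is divergence free, so the energy $E=\int T_{00}\,dx$ is conserved. For homogeneous $W$, both (1.1) and $E$ are invariant under $(A,\phi)\mapsto\lambda(A,\phi)(\lambda t,\lambda x)$. The problem is therefore energy critical. We also use the characteristic number
$$\mathbf c=\int\mathsf c\,dx,\qquad \mathsf c=\langle F_{12},F_{34}\rangle+\langle F_{13},F_{42}\rangle+\langle F_{14},F_{23}\rangle ,$$
which vanishes for topologically trivial data.

A *soliton* is a Lorentz boost $L_v\mathcal Q$, $|v|<1$, of a nonflat, finite energy Yang–Mills connection $\mathcal Q$ on $\mathbb R^4$. The ground state energy $E_{GS}$ is the infimum of the energies of such $\mathcal Q$. It is infinite if $\mathfrak g$ is abelian.

We say that a solution *scatters* if, for some $t_0$, a gauge transformation of class $H^2_{loc}$ on $(t_0,\infty)\times\mathbb R^4$ achieves
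$$\partial^jA_j=0,\qquad (A,\phi)\in L^2_tL^8_x,\qquad \nabla_{t,x}(A,\phi)\in L^\infty_tL^2_x .$$
As in [KT, OT4], scattering thus means finiteness of a critical space-time norm. Our main result is the following.

**Theorem 1.** *Smooth initial data with $\mathbf c=0$ and $E<2E_{GS}$ have a global smooth solution of (1.1). If in addition $W$ is homogeneous and $\phi(0)\in L^4$, then the solution scatters in both time directions.*

This is a consequence of a statement with no restriction on the energy. We say that a solution *bubbles* along points $(t_n,x_n)$ and scales $r_n$ if the fields $r_n(A,\phi)(t_n+r_nt,x_n+r_nx)$ converge to a soliton on a slab $(-c,c)\times\mathbb R^4$, in the following sense. Locally and in suitable gauges, the connections converge in $L^2_tH^1_x$ and the curvatures converge in $L^2$. The Higgs part of the energy density tends to zero in $L^1_{loc}$.

**Theorem 2.** *Consider smooth initial data for (1.1).*

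*(i) (Finite time) Either the solution is smooth for all $t\ge0$, or it bubbles along a sequence $(t_n,x_n)\to(T,x_0)$ with $t_n<T<\infty$, $\limsup|x_n-x_0|/(T-t_n)<1$ and $r_n/(T-t_n)\to0$.*

*(ii) (Infinite time) Let $W$ be homogeneous, $E<\infty$ and $\phi(0)\in L^4$, and let the solution be smooth for all $t\geq 0$. Then either it scatters, or it bubbles along a sequence with $t_n\to\infty$, $\limsup|x_n|/t_n<1$ and $r_n/t_n\to0$.*

In particular, the Higgs field carries no part of a bubble. Both theorems concern smooth data. We make no claim about rough data, or about continuity of the flow in the energy space.

### 1.1. Earlier work

In $3+1$ dimensions the problem is subcritical. There Eardley–Moncrief [EM] proved global regularity for nonnegative invariant potentials of degree at most four. Finite energy solutions were constructed by Klainerman–Machedon [KM] for Yang–Mills, and by Keel [Ke] for Yang–Mills–Higgs.

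In $4+1$ dimensions two special cases are understood. The first is the Maxwell–Klein–Gordon system, where $G=U(1)$ and $W=0$. Small energies were treated by Krieger–Sterbenz–Tataru [KST], and large ones by Oh–Tataru [OT1] and Krieger–Lührmann [KL]. The second is pure Yang–Mills, where $V=0$. Krieger–Tataru [KT] treated small energies, and Oh–Tataru [OT2, OT3, OT4] proved the threshold and dichotomy theorems. Their threshold $2E_{GS}$ is sharp, see [OT4, §1.2], and it is the one in Theorem 1.

For a nonabelian field coupled to a scalar, Pecher [Pe] proved local well-posedness for small data in $H^s$, $s>9/7$. To our knowledge, global regularity for (1.1) was open even at small energy.

### 1.2. Outline of the argument

We follow the two-part scheme introduced by Sterbenz–Tataru [ST] for wave maps and carried over to gauge fields in [OT1, OT4]. First, dispersed solutions are regular. Second, a solution which does not bubble becomes dispersed.

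In the first part, the low-high interactions with the connection are not perturbative. Rodnianski–Tao [RT] removed them by a pseudodifferential gauge transformation. In the nonabelian case, [KT] builds its symbol by an ordered integration over scales in the compact group, after discarding a frequency dependent range of small angles. The ordered construction goes back to [Tao, Ta]. We use both devices, but we take the ordered product in the unitary group of $L^2$, and we order the factors by modulation. No symbol calculus for the product is then needed, and no smallness.

The resulting linear estimate has a constant which is almost linear in the norm of the low frequencies. This lets us replace the induction on energy of [ST, OT2] by Gronwall's inequality in the frequency variable, and to stay in the Coulomb gauge. We also use the null structure of [KM], a physical space form of the improved Strichartz estimates of [KlT], and the second null structure of Machedon–Sterbenz [MS] and [KST]. The estimates are all proved below.

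In the second part, a maximum principle shows that the Higgs field disappears from the interior of light cones. What remains there is a Yang–Mills field.

### 1.3. Notation and quoted results

We write $\partial=\nabla_{t,x}$, $D=-i\nabla$, $\omega(D)=D/|D|$ and $L^qL^p=L^q_tL^p_x$. The ball $B_R$ is centered at the origin. Frequencies $\lambda,\mu,\nu$ and angles $\theta\le1$ are dyadic. The projection $f_\lambda=P_\lambda f$ has Fourier support in $\lambda/2\le|\xi|\le2\lambda$, and $\tilde P_\lambda$ is a slightly wider cutoff with $\tilde P_\lambda P_\lambda=P_\lambda$. The letters $c,C$ denote small and large positive constants. We put
$$\Phi=(A_1,\dots,A_4,\phi),\qquad Y=(\Phi,A_0).$$

Besides standard linear theory and the classical local theory of §2.1, we quote four results.

**(Q1)** [U1, U2], see [OT4, Theorem 1.5]. An $H^1_{loc}$ weak Yang–Mills connection on a Riemannian four-manifold is locally gauge equivalent to a smooth one.

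**(Q2)** [U2]. A Yang–Mills connection on $B_r\subset\mathbb R^4$ with $\|F\|_{L^2}$ small enough satisfies $|F(0)|\lesssim r^{-2}\|F\|_{L^2}$.

**(Q3)** [OT4, Theorem 1.6], based on [GKS]. A nonflat, finite energy Yang–Mills connection on $\mathbb R^4$ satisfies either $E(\mathcal Q)\ge2E_{GS}$ or $|\mathbf c(\mathcal Q)|=E(\mathcal Q)\ge E_{GS}$.

**(Q4)** [GMO]. On $\mathbb R^4$,
$$\|f\|_{L^4}^2\lesssim\|\nabla f\|_{L^2}\|f\|_{\dot B^{-1}_{\infty,\infty}}\lesssim\|\nabla f\|_{L^2}\sup_{x,r}r^{-1}\|f\|_{L^2(B(x,r))}.$$

### 1.4. Plan of the paper

Section 2 contains the local theory and the fixed time bounds, and Section 3 the function spaces. In Section 4 we reduce Theorems 1 and 2 to four propositions. The first is proved in Section 5, the second in Sections 6 and 7, and the last two in Section 8.

## 2. Local theory and elliptic bounds

### 2.1. Smooth solutions

In the temporal gauge $A_0=0$, (1.1) is a semilinear symmetric hyperbolic system for $(A,\phi,F,\mathbf D\phi)$, with unit speed of propagation. It propagates the constraints. Hence smooth data have a maximal smooth development $\{0\le t<\mathsf T(x)\}$, where $\mathsf T$ is either $1$-Lipschitz or identically infinite. Data which are gauge equivalent on a ball have gauge equivalent solutions in its domain of dependence.

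Call data *regular* if $\Phi\in L^4$ and $\nabla\Phi,F_{0j},\mathbf D_0\phi\in H^\infty$. When the Higgs nonlinearity is a homogeneous cubic, energy estimates show that such data have a regular solution. It continues as long as $(\phi,\mathbf D\phi,F)$ remains bounded.

### 2.2. The Coulomb gauge

A connection on a ball or on $\mathbb R^4$ is *Coulomb* if $\operatorname{div}A=0$ and its normal component vanishes on the boundary, if there is one. The next lemma is Uhlenbeck's continuity method [U1]. It needs smallness of $A$ in $L^4$, but no smallness of the energy.

**Lemma 2.1.** *There is $\epsilon_0>0$ such that the following holds on any ball and on $\mathbb R^4$.*

*a) If $A$ is Coulomb, $\nabla A\in L^2$ and $\|A\|_{L^4}\le\epsilon_0$, then $\|\nabla A\|_{L^2}+\|A\|_{L^4}\lesssim\|F\|_{L^2}$.*

*b) Let $A^s$, $0\le s\le1$, be a smooth path of smooth connections. On $\mathbb R^4$ assume $A^s\in L^4$ and $\nabla A^s,\partial_sA^s\in H^\infty$. Let $A^0$ be Coulomb, with $\|A^0\|_{L^4}<\epsilon_0$. Then there is a smooth path of gauge transformations $O^s$, $O^0=1$, which make $A^s$ Coulomb. It is defined up to $s=1$, or until the $L^4$ norm of the new connection reaches $\epsilon_0$. Further, $a_0=-\partial_sO\,O^{-1}$ satisfies $\|\nabla a_0\|_{L^2}+\|a_0\|_{L^4}\lesssim\|\partial_sA^s\|_{L^2}$.*

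*Proof.* a) The div-curl estimate gives $\|\nabla A\|_{L^2}+\|A\|_{L^4}\lesssim\|F\|_{L^2}+\|A\|_{L^4}^2$.

b) The transformed connection satisfies $\partial_s\tilde A=O(\partial_sA)O^{-1}+\tilde{\mathbf D}a_0$. Define $a_0$ by requiring this field to be orthogonal to all gradients, with $a_0\in\dot H^1$ on $\mathbb R^4$ and $a_0$ of mean zero on a ball. This problem is coercive for $\|\tilde A\|_{L^4}\le2\epsilon_0$, which gives the bound on $a_0$. By elliptic regularity, $\partial_sO=-a_0O$ is an ordinary differential equation in high Sobolev norms. It preserves the Coulomb condition.

While $\|\tilde A\|_{L^4}\le\epsilon_0$, the div-curl estimate also gives the subcritical bound $\|\nabla\tilde A\|_{L^3}\lesssim\|F\|_{L^3}$. Its differentiated forms then control all higher norms of $\tilde A$, and hence of $O$, by gauge invariant norms of $F$. So the solution continues. ∎

We use three kinds of paths.

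* The path $sA(sx)$ on a ball runs through the restrictions of $A$ to concentric balls. With part a), it shows that small $\|F\|_{L^2}$ implies the existence of a Coulomb gauge.
* Along the path $sA$, with $A\in C_c^\infty(\mathbb R^4)$, the field $\Omega=\nabla O\,O^{-1}$ satisfies $\operatorname{div}\Omega=\operatorname{div}(sOAO^{-1})$ and $|\operatorname{curl}\Omega|\lesssim|\Omega|^2$. Thus $\|\Omega\|_{L^4}\lesssim\|A\|_{L^4}+\|\Omega\|_{L^4}^2$. If $\|A\|_{L^4}$ is small, then $A$ has a Coulomb representative of $L^4$ norm $O(\|A\|_{L^4})$.
* With $s=t$, a regular solution with Coulomb data becomes a *regular Coulomb solution*, with $A_0=a_0$, as long as $\|(A_j)\|_{L^4}<\epsilon_0$.

Let $\mathbb P$ act as the Leray projection on $\mathfrak g^4$ and as the identity on $V$. Put
$$J_\alpha=\sum_i[A_i,\partial_\alpha A_i]+\phi\times\partial_\alpha\phi,\qquad J=(J_1,\dots,J_4,0),\qquad H=(\partial A_0,\,Y\otimes Y).$$
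A product such as $Y\cdot H$ denotes a bilinear expression with constant coefficients. For a homogeneous cubic nonlinearity, the equations in the Coulomb gauge are
$$\begin{aligned}\Box\Phi&=\mathbb P\big(-2A^\alpha\partial_\alpha\Phi+J+Y\cdot H\big),\\ \Delta A_0&=J_0+Y\cdot H,\\ \Delta\partial_tA_0&=\operatorname{div}\big(Y\cdot\partial Y+Y\cdot H\big).\end{aligned}\tag{2.1}$$
The last line is the divergence of the equation for $A_j$. As an equation for $\partial_tA_0$ it is a contraction in both $L^2$ and $L^4$. So regular Coulomb solutions have $\partial Y\in C^\infty_tH^\infty$.

Suppose that $\|(F,\mathbf D\phi)\|_{L^2}^2\le E$ and $\|\Phi\|_{L^4}\le\epsilon$, with $\epsilon$ small in terms of $E$. The Gauss law bounds $\Delta A_0+\partial^j[A_j,A_0]$ by $\epsilon\sqrt E$ in $L^{4/3}$. With Lemma 2.1 a) and the last line of (2.1), we obtain
$$\|\partial\Phi\|_{L^2}\le C(E),\qquad \|Y\|_{L^4}+\|H\|_{L^2}\le C(E)\epsilon.\tag{2.2}$$

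### 2.3. Excision

The next lemma is a simple form of the initial data surgery in [OT3].

**Lemma 2.2.** *Consider smooth data on $\overline{B_{4R}}$, with $\|\Phi\|_{L^4}\le\eta\ll1$ and $\|(F,\mathbf D\phi)\|_{L^2(B_{4R}\setminus B_{2R})}\le\eta$. There are regular Coulomb data on $\mathbb R^4$, gauge equivalent to these on $B_{2R}$, such that*
$$\|\Phi\|_{L^4}+\|(F,\mathbf D\phi)\|_{L^2(|x|>2R)}\lesssim\eta .$$

*Proof.* Multiply the four data by a cutoff equal to $1$ on $B_{2R}$ and supported in $B_{3R}$, and call the new connection $A'$. The two bounds hold. The Gauss law now fails by a smooth function $q_0$, supported in the annulus, with $\|q_0\|_{L^{4/3}}\lesssim\eta$.

Cover $\mathbb R^4\setminus\{0\}$ by finitely many open cones $\Gamma_i$ of aperture less than $\pi/2$, with a homogeneous partition of unity $\psi_i$. Let $K_i=x|x|^{-4}k_i(x/|x|)$ be supported in $\Gamma_i$, with $k_i$ smooth and of integral one. Then $\mathcal Tq=\sum K_i*(\psi_iq)$ is a right inverse of the divergence, and it maps $L^{4/3}$ to $L^2$. It preserves vanishing on $B_{2R}$, because $|y+z|\ge|y|$ for $y,z\in\Gamma_i$.

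Solve $q+[A'^j,\mathcal T_jq]=-q_0$ by iteration in $L^{4/3}$. The solution is supported in the annulus, and it is smooth since $\mathcal T$ gains a derivative. Adding $\mathcal Tq$ to the electric field restores the Gauss law. Finally, pass to the Coulomb gauge along the path $sA'$. ∎

### 2.4. Energy in cones

Let $L=\partial_t+\partial_r$, and let $a,b$ index an orthonormal frame tangent to the spheres. The energy flux density through the cone $|x|=t$ is $\mathsf n=T(L,\partial_t)=\mathsf n_0+W$, where
$$2\mathsf n_0=\sum_a|F_{La}|^2+|F_{0r}|^2+\sum_{a<b}|F_{ab}|^2+|\mathbf D_L\phi|^2+\sum_a|\mathbf D_a\phi|^2 .$$
We consider two situations. In each, "the limit" refers to the indicated limit in $t$.

**(C0)** The solution is smooth in $\{|x|<5t,\ 0<t\le t_1\}$, and $t\to0$.

**(C∞)** $W$ is homogeneous, the solution is smooth for $t\ge t_1>0$, it has finite energy, $\phi(t)\in L^4$, and $t\to\infty$.

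**Lemma 2.3.** *In both cases the energy in $B_{4t}$ and $\|\phi(t)\|_{L^4(B_{4t})}$ are bounded, and the flux*
$$\mathcal F(t',t'')=\int_{t'}^{t''}\!\!\int_{|x|=t}\big(\mathsf n+t^{-2}|\phi|^2\big)$$
*is bounded uniformly in $t',t''$. In case (C0), moreover, $\int_{t<|x|<4t}(T_{00}+|x|^{-2}|\phi|^2)\,dx\to0$.*

*Proof.* The energy identity bounds the energy in $B_{4t}$ and the flux of $\mathsf n$. For scalar functions, with norms in $L^2(\mathbb S^3)$, Cauchy–Schwarz gives
$$r^2\|f(r)\|^2\lesssim\int_r^{r_1}\frac rs\,\|\partial_sf\|^2s^3\,ds+r^2\|f(r_1)\|^2 .$$
Let $\beta(t)=t^{-1}\int_{|x|=t}|\phi|^2$, and take $f=|\phi|$. In case (C0), apply the inequality along the cone. This gives $\beta(t)\to0$. In case (C∞), apply it at fixed time with $r_1\to\infty$. This shows that $\beta$ is bounded. The $L^4$ bound follows from Sobolev's inequality. Hardy's inequality along the cone bounds $\int_{t'}^{t''}\beta\,dt/t$ by $C\beta(t'')$ plus a multiple of the flux of $\mathsf n$.

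In case (C0), let $t<t'$. The energy in $B_{4t}\setminus B_t$ at time $t$ is at most the energy in $B_{t'+3t}\setminus B_{t'}$ at time $t'$, plus $\mathcal F(0,t')$. Let $t\to0$ and then $t'\to0$. The term $|x|^{-2}|\phi|^2$ is controlled by this energy and $\beta(t)$. ∎

## 3. The function spaces

### 3.1. Local mass norms and angular multipliers

With the sum running over a grid of cubes $q$ of side $\mu^{-1}$, set
$$\|f\|_{\mathcal M_\mu}=\Big(\sum_q\|f\|_{L^2(q)}^8\Big)^{1/8}\le\|f\|_{L^2}.$$
For $\theta<1$, let $\mathcal K_\theta$ be a maximal $\theta$-separated subset of $\mathbb S^3$. Let $P_\kappa$, $\kappa\in\mathcal K_\theta$, be an angular partition of unity, with $P_\kappa$ supported within distance $2\theta$ of $\kappa$. For $\theta=1$ we use the trivial partition.

A *$\theta$-multiplier* at frequency $\lambda$ has as symbol a bump function adapted to $O(1)$ radial boxes of size $\lambda\times(\lambda\theta)^3$. Its kernel is integrable. It maps $L^p$ to $L^q$, $q\ge p$, with norm $O((\lambda^4\theta^3)^{1/p-1/q})$.

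Let $f_1,f_2,f_3$ be frequency localized, let $\mu$ be the lowest of the three frequencies, and apply a $\theta$-multiplier to the function of frequency $\mu$. Then
$$\Big|\int f_1f_2f_3\,dx\Big|\lesssim\theta^{3/8}\mu^2\|f_1\|_{\mathcal M_\mu}\|f_2\|_{L^2}\|f_3\|_{L^2}.\tag{3.1}$$
To see this, take $\mu=1$. At frequency $O(1)$, the norms $\ell^p_qL^2$, $\ell^p_qL^\infty$ and $L^p$ are equivalent. Use Hölder's inequality over the cubes, and estimate the low frequency function by Bernstein's inequality $L^8\to L^\infty$ or $L^2\to L^{8/3}$. Similarly,
$$\|\tilde P_1(f_1f_2)\|_{L^4}\lesssim\|f_1\|_{\mathcal M_1}\|f_2\|_{\mathcal M_1}.\tag{3.2}$$

The kernel of $e^{it|D|}P_1$ is $O(\langle t\rangle^{-3/2}\langle|t|-|x|\rangle^{-10})$. By Schur's test, this operator has $L^2$ norm $O(\langle\mu^2t\rangle^{-3/2})$ between any two cubes of side $\mu^{-1}\ge1$. Interpolation with the $L^2$ bound gives
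$$\|e^{it|D|}P_1\|_{\mathcal M_\mu^*\to\mathcal M_\mu}\lesssim\langle\mu^2t\rangle^{-9/8}.\tag{3.3}$$

### 3.2. The spaces $S$, $N$ and $N^*$

Write $\tilde w(t)=e^{-it|D|}w(t)$. For a family of operators, write $\tilde B(t)=e^{-it|D|}B(t)e^{it|D|}$. We denote by $\|B\|_{L^q}$ the $L^q_t$ norm of the $L^2$ operator norm. Define
$$\|w\|_{N^*}=\|w\|_{L^\infty L^2}+\sup_{t'\ne0}|t'|^{-1/2}\|\tilde w(\cdot+t')-\tilde w\|_{L^2L^2},$$
$$\|f\|_N=\sup_{\|v\|_{N^*}\le1}\Big|\int\langle f,v\rangle\,dt\Big|\le\|f\|_{L^1L^2}.$$
For $w$ at frequency $\approx\lambda$, let
$$\|w\|_S=\|w\|_{N^*}+\sup\ \mu\lambda^{-1/2}\Big(\sum_{\kappa\in\mathcal K_\theta}\|P_\kappa w\|^2_{L^2\mathcal M_\mu}\Big)^{1/2}.$$
The supremum is over $\mu\le\lambda$ and $(\mu/\lambda)^{1/4}\le\theta\le1$. These are norms for $+$ waves, and $-$ waves are measured through their complex conjugates. By (3.3) and the $TT^*$ argument, free waves with $L^2$ data belong to $S$. Multiplication by the indicator function of a time interval is bounded on $S$ and on $N^*$.

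We also use the weaker norm
$$\|w\|_{\rm Str}=\|w\|_{L^\infty L^2}+\sup_{\mu\le\lambda}\mu\lambda^{-1/2}\|w\|_{L^2\mathcal M_\mu}.$$
It controls $\lambda^{-1}\|w\|_{L^2L^8}$. For $\lambda=1$ it therefore controls the $L^{7/2}L^{7/2}$, $L^4L^{16/5}$ and $L^5L^{20/7}$ norms.

Let $Q^\pm_{\le d}$ have symbol $\chi((\tau\mp|\xi|)/d)$, where $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$. Put $Q_d=Q_{\le d}-Q_{\le d/4}$ and $Q_{>d}=1-Q_{\le d}$. On a $\pm$ wave we always use the matching sign. Then $Q_{\le d}$ is bounded on $N^*$, and $\|Q_{>d}w\|_{L^2L^2}\lesssim d^{-1/2}\|w\|_{N^*}$.

Since $Q_dw$ is a superposition of modulated free waves,
$$\|Q_dw\|_{L^2\mathcal M_\mu}\lesssim\min(\lambda^{1/2}\mu^{-1},d^{-1/2})\|w\|_{N^*}.$$
Summing the high modulations gives
$$\|Q_{\le d}w\|_{\text{Str}}\lesssim\big(1+\log_+(\lambda/d)\big)\|w\|_S,\qquad \|Q_{\le d}w\|_{L^2\mathcal M_\mu}\lesssim\frac{\lambda^{1/2}}{\mu}\big(1+\log_+(\mu/d)\big)\|w\|_S.\tag{3.4}$$

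Finally, suppose that $\tilde B$ has time frequencies $|\tau|\ge d$, and that $w$ or $v$ has compact support in time. Then
$$\Big|\int\langle Bw,v\rangle\,dt\Big|\lesssim d^{-1/2}\|B\|_{L^2}\|w\|_{N^*}\|v\|_{N^*},\tag{3.5}$$
because $w$ or $v$ must have modulation at least $d/8$.

## 4. Proof of the main results

### 4.1. Dispersed solutions

The analytic core of the paper is the following a priori bound.

**Theorem 3.** *Replace $\nabla W$ in (1.1) by any homogeneous cubic polynomial map. For each $E$ there is $\epsilon(E)>0$ such that every regular Coulomb solution on $I=[0,t_*]$ with*
$$\|(F,\mathbf D\phi)\|^2_{L^\infty L^2}\le E,\qquad\|\Phi\|_{L^\infty L^4}\le\epsilon\le\epsilon(E)$$
*satisfies $\|Y\|_{L^2L^8}\le C(E)$ and $\|\partial Y\|_{L^\infty\dot H^k}\le C(E)\|\partial\Phi(0)\|_{\dot H^k}$ for $k=0,4$.*

Extend $\Phi$ outside $I$ as a free wave, and $A_0$ by zero. The first two equations in (2.1) then hold everywhere, with their right sides multiplied by $1_I$. Put $u=(\partial_t+i|D|)\Phi$, so that
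$$(\partial_t-i|D|)u=-\Box\Phi,\qquad\partial_\alpha\Phi=\tfrac12(\ell^+_\alpha u+\ell^-_\alpha\bar u),\qquad\ell^\pm=(1,\pm\omega(D)).$$
We measure the solution by the sequences
$$s_\lambda=\|u_\lambda\|_S,\qquad h_\lambda=\|H_\lambda\|_{L^\infty(I)L^2}+\lambda^{1/2}\|H_\lambda\|_{L^2(I)L^2},\qquad g_\lambda=s_\lambda+h_\lambda,$$
in the norms $\|s\|_{(k)}=\|\lambda^ks_\lambda\|_{\ell^2}$. These norms are finite, and they depend continuously on $t_*$ because the solution is regular. At $t_*=0$, (2.2) gives $\|s\|_{(0)}\le C(E)$ and $\|h\|_{(0)}\le C(E)\epsilon$. We make the bootstrap assumption
$$\|s\|_{(0)}\le M,\qquad\|h\|_{(0)}\le1.\tag{4.1}$$

In Sections 4.1 and 5–7, implicit constants do not depend on $E$ or $M$, and $o(1)$ tends to zero as $\epsilon\to0$ with $E,M$ fixed. We also use a dyadic frequency gap $K$. It tends to infinity so slowly that each of the finitely many errors of the form $C(K)o(1)$ below is again $o(1)$.

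For a $\mathfrak g$-valued field $a=(a_0,a_j)$ with $\partial^ja_j=0$, let
$$\mathcal A[a]=\tilde P_\lambda\big(a_j\omega_j(D)-a_0\big)\tilde P_\lambda .$$
Let $\mathcal A_\lambda$ be the skew-adjoint part of $\mathcal A[A_{\le\lambda/K}]$. We define $f_\lambda$ by the paradifferential equation
$$(\partial_t-i|D|)u_\lambda=1_I\mathcal A_\lambda u_\lambda+f_\lambda.\tag{4.2}$$

**Proposition 4.1.** *Under (4.1), for $k=0,4$,*
$$\|h\|_{(k)}+\big\|\lambda^k\|f_\lambda\|_N\big\|_{\ell^2}\le o(1)\|s\|_{(k)}.$$

**Proposition 4.2.** *Assume (4.1), and let $y_\lambda=e+\sum_{\nu<\lambda}s_\nu^2$. If $\epsilon$ is small enough, then*
$$s_\lambda\le C(E)(y_\lambda\log y_\lambda)^{1/2}\|u_\lambda(0)\|_{L^2}+C(E,M)\|f_\lambda\|_N.$$

*Proof of Theorem 3.* Let $c_\lambda=\|u_\lambda(0)\|_{L^2}+C(E,M)\|f_\lambda\|_N$. By Proposition 4.1, $\sum c_\lambda^2\le C(E)$ for small $\epsilon$. Since $y_{2\lambda}=y_\lambda+s_\lambda^2$, Proposition 4.2 gives
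$$\log y_{2\lambda}\le\big(1+C(E)c_\lambda^2\big)\log y_\lambda .$$
As $y_\lambda\to e$ for $\lambda\to0$, we get $\|s\|_{(0)}\le M_0(E)$, with $M_0$ independent of $M$. Take $M=2M_0$. Both bounds in (4.1) then improve, so they hold on all of $I$.

The two propositions now give $\|s\|_{(k)}\le C(E)\|u(0)\|_{\dot H^k}+o(1)\|s\|_{(k)}$. The theorem follows, using the Littlewood–Paley inequality for the $L^2L^8$ bound. ∎

### 4.2. From no bubbling to dispersion

**Proposition 4.3.** *In case (C0) or (C∞), one of the following holds in the limit. Either the solution bubbles, along a sequence with $\limsup|x_n|/t_n<1$ and $r_n/t_n\to0$, or*
$$\int_{B_t}\big(\mathsf n+|x|^{-2}|\phi|^2\big)\,dx\to0 .$$

**Proposition 4.4.** *For all $E,\eta>0$ there is $\eta'>0$ with the following property. Consider smooth Coulomb data on $\overline{B_R}$, or regular Coulomb data on $\mathbb R^4$, with*
$$\|(A_j)\|_{L^4}\le\epsilon_0,\qquad\|(F,\mathbf D\phi)\|_{L^2}^2\le E,\qquad\int\big(\mathsf n_0+|x|^{-2}|\phi|^2\big)\,dx\le\eta'.$$
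*Then $\|\Phi\|_{L^4}\le\eta$.*

*Proof of Theorem 2.* **Step 1** (*Localization at a singular point*). Suppose $\mathsf T\not\equiv\infty$, and let $x_0$ minimize $\mathsf T(x)+|x|/5$. Move $(\mathsf T(x_0),x_0)$ to the origin and reverse time. We are then in case (C0), and the solution does not extend smoothly past the origin.

Assume that it does not bubble. By Proposition 4.3 and Lemma 2.3,
$$\int_{B_{4t}}\big(\mathsf n+|x|^{-2}|\phi|^2\big)+\int_{B_{4t}\setminus B_t}T_{00}\to0.\tag{4.3}$$
Let $\eta$ be small in terms of the energy, and let $t_0$ be small in terms of $\eta$. At time $t_0$, apply Lemma 2.1 b) on $B_{4t_0}$ to the path $sA(sx)$. Proposition 4.4 holds on all the concentric balls, and it keeps the $L^4$ norm below $\eta$. So we obtain a gauge on $B_{4t_0}$ with $\|\Phi\|_{L^4}\le\eta$. Lemma 2.2, with $R=t_0$, gives regular Coulomb data on $\mathbb R^4$.

To make the nonlinearity cubic, let $\sigma$ be the free wave with data $(\zeta(x/t_0),0)$ at time $t_0$, where $\zeta\in C^\infty_c$ equals $1$ on $B_2$. Then
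$$\|\partial\sigma\|_{L^2}+\|\sigma\|_{L^4}\lesssim t_0,\qquad\|\partial_t\sigma\|_{L^4}\lesssim1 .$$
Replace $W$ by the nonnegative quartic form $\hat W=\sigma^4W(\phi/\sigma)$. We view $\sigma$ as a further component of the Higgs field, on which $G$ acts trivially, so that Theorem 3 applies to the new system. For $t\le t_0$ we have $\sigma=1$ in $|x|\le t+t_0$. In that region the new solution is therefore gauge equivalent to the old one.

**Step 2** (*Continuation*). Solve the new system backward from $t_0$, in the Coulomb gauge. Its energy, formed with $\hat W$, has time derivative $\int\partial_\sigma\hat W\,\partial_t\sigma$. So it changes by $O(t_0)$ on $(0,t_0]$.

The energy in $B_t$ changes by at most $\mathcal F(0,t_0)$. Hence the energy outside $B_t$ remains $O(\eta^2)$. By Hardy's inequality, so does $\int_{|x|>t}|x|^{-2}|\phi|^2$. Inside $B_t$ we have (4.3).

Thus Proposition 4.4 applies on $\mathbb R^4$ at each time $t\in(0,t_0]$ of existence. It keeps $\|\Phi\|_{L^4}$ below both $\epsilon_0/2$ and the threshold of Theorem 3. So the Coulomb gauge persists, and Theorem 3 bounds $(\phi,\mathbf D\phi,F)$ uniformly. The new solution continues past $t=0$, and so does the old one near the origin. This contradiction proves (i).

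**Step 3** (*Scattering*). In (ii) we have $\phi(t)\in L^4$, since $|\phi(t)|-|\phi(0)|$ and $\nabla|\phi(t)|$ lie in $L^2$. Translate time so that the initial energy outside the cone $|x|\le t$ is as small as we wish. This exterior energy does not increase, and it controls $\int_{|x|>t}|x|^{-2}|\phi|^2$.

If there is no bubbling, then by Proposition 4.3 the integral $\int_{\mathbb R^4}(\mathsf n+|x|^{-2}|\phi|^2)$ is small for all $t\ge t_0$. For any $R>t_0$, repeat Steps 1 and 2 forward in time, starting from the ball $B_{4R}$ at time $t_0$. No field $\sigma$ is needed. We obtain a Coulomb solution on $[t_0,R]$, which is gauge equivalent to ours on $[t_0,R]\times B_R$. It obeys the $L^2L^8$ and energy bounds of Theorem 3, uniformly in $R$.

The corresponding gauge transformations are bounded in $H^2_{loc}$. A weak limit as $R\to\infty$ proves scattering. ∎

*Proof of Theorem 1.* It suffices to exclude bubbling. The $4$-form $\frac12\langle F\wedge F\rangle$ is closed. Its density is $\mathsf c$ on time slices, where $|\mathsf c|\le T_{00}$, and on light cones it is bounded by the energy flux density. Integrating over backward cones gives
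$$\int_B(T_{00}\pm\mathsf c)(t)\,dx\le E\pm\mathbf c=E$$
for each ball $B$ whose past lies in the region of smoothness. A bubble would therefore satisfy $E(L_v\mathcal Q)+|\mathbf c(\mathcal Q)|\le E$.

The stress tensor of $\mathcal Q$ is integrable and divergence free, so it has integral zero. Hence $E(L_v\mathcal Q)=(1-|v|^2)^{-1/2}E(\mathcal Q)\geq E(\mathcal Q)$. Now (Q3) gives $E\ge2E_{GS}$, a contradiction. ∎

## 5. Bilinear estimates and the perturbative terms

In this section, a bilinear interaction has input frequencies $\lambda_1,\lambda_2$ and output frequency $\nu$. The smallest of the three is $\mu$, and the largest is $\Lambda$.

We use the following *summation rule*. Suppose that dyadic quantities $q(\nu,\lambda_1,\lambda_2)$ are $O((\mu/\Lambda)^cg_{\lambda_1}g_{\lambda_2})$. Suppose also that, for each fixed bound on $\Lambda/\mu$, they are at most $o(1)(g_{\lambda_1}+g_{\lambda_2})$. Then
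$$\Big\|\sum_{\lambda_1,\lambda_2}q\Big\|_{(k)}\le o(1)\|g\|_{(k)},\qquad k=0,4.$$
This follows from Schur's test, since $\nu\lesssim\max(\lambda_1,\lambda_2)$.

### 5.1. Products

All norms here are taken over $I$. Let $\mathsf G=(\partial Y,H)$, so that $\|\mathsf G_\lambda\|_{\rm Str}+\lambda\|Y_\lambda\|_{\rm Str}\lesssim g_\lambda$. For $p=P_\nu(Y_{\lambda_1}\cdot\mathsf G_{\lambda_2})$, Bernstein's inequality, (3.1) and (3.2) give
$$\nu^{-1}\|p\|_{L^\infty L^2}+\nu^{-1/2}\|p\|_{L^2L^2}\lesssim(\mu/\Lambda)^{1/2}g_{\lambda_1}g_{\lambda_2},\qquad\nu^{-1}\|p\|_{L^1L^4}\lesssim g_{\lambda_1}g_{\lambda_2}.\tag{5.1}$$
In the $L^2L^2$ bound, $Y$ is placed in $L^2\mathcal M_\mu$. In the $L^1L^4$ bound, both factors are placed in $L^2L^8$ if $\nu\approx\Lambda$, and in $L^2\mathcal M_\nu$ otherwise. Likewise, (3.1) gives
$$\|P_\nu(Y_{\lambda_1}\cdot H_{\lambda_2})\|_{L^1L^2}\lesssim(\mu/\Lambda)^{1/2}g_{\lambda_1}h_{\lambda_2}.\tag{5.2}$$

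Let all three frequencies be comparable to $1$. By (2.2), $\|Y_{\lambda_1}\|_{L^\infty L^\infty}=o(1)$. Interpolating with $L^{7/2}L^{7/2}$ and using Bernstein's inequality, we get $\|Y_{\lambda_1}\|_{L^4L^{16/3}}=o(1)$. Since $\mathsf G_{\lambda_2}\in L^4L^{16/5}$, the first two norms in (5.1) are at most $o(1)g_{\lambda_2}$. So the summation rule applies to them. It also applies to the $L^{5/4}L^{20/7}$ norm, which lies between $L^1L^4$ and $L^2L^2$.

The right sides of (2.1) are made of products $Y\cdot\mathsf G$. Each component of $H$ is a multiplier of order $-1$ applied to such products. Hence $\|h\|_{(k)}\le o(1)\|g\|_{(k)}$, which yields
$$\|h\|_{(k)}\le o(1)\|s\|_{(k)}.\tag{5.3}$$
We also obtain $\|r\|_{(0)}=o(1)$, where
$$r_\nu=\nu^{-1/2}\|P_\nu(\Box\Phi,\Delta A_0)\|_{L^2L^2}+\nu^{-4/5}\|P_\nu(\Box\Phi,\Delta A_0)\|_{L^{5/4}L^{20/7}}.\tag{5.4}$$

### 5.2. Null forms

We write $\mathcal N(w_1,w_2)$ for any of the following expressions, composed with constant tensors and homogeneous multipliers of order zero:

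* $w_{1,j}\,\omega_j(D)w_2$, with $\partial^jw_{1,j}=0$;
* the Leray projection of $w_1\,\omega(D)w_2$;
* either of these with the two inputs exchanged.

Each input is a $+$ wave or a $-$ wave. We need two facts.

**(N1)** If both inputs and the output have modulation $O(d)$, then their three spatial frequencies lie within angle $O((d/\mu)^{1/2})$ of a common line. This follows from the identity
$$(|\xi|\pm|\eta|)^2-|\xi+\eta|^2=\pm|\xi||\eta|\,\Big|\frac\xi{|\xi|}\mp\frac\eta{|\eta|}\Big|^2.\tag{5.5}$$

**(N2)** If the three frequencies are localized within angle $O(\theta)$ of a line $\mathbb R\kappa$, then $\mathcal N$ is $\theta$ times a sum of $O(1)$ terms $m_3(m_1w_1\,m_2w_2)$, where the $m_i$ are $\theta$-multipliers. Indeed, near that line both $\omega(\xi)\mp\kappa$ and the Leray projection of $\kappa$ have size $\theta$.

**Lemma 5.1.** *a) For waves $w_i$ at frequencies $\lambda_i$,*
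$$\|1_IP_\nu\mathcal N(w_1,w_2)\|_N\lesssim(\mu\Lambda)^{1/2}\|w_1\|_S\|w_2\|_S .$$

*b) Let $w_i$ be components of $u_{\lambda_i}$ or $\bar u_{\lambda_i}$. For each fixed bound on $\Lambda/\mu$, the left side is at most $o(1)\Lambda(s_{\lambda_1}+s_{\lambda_2})$.*

*Proof.* a) Take $\mu=1$, and test against $v\in N^*$ supported in $I$. Decompose according to the largest of the three modulations, $d$, and put $\theta=\min(1,d^{1/2})$. Divide the three functions into caps of size $\theta$. By (N1) the sum over caps is essentially diagonal, and by (N2) we gain a factor $\theta$.

Place the function of modulation $d$ in $L^2L^2$. At least one of the other two is an input. Place it in $L^2\mathcal M_1$ by (3.4), and place the last function in $L^\infty L^2$. At each fixed time we use (3.1), and we sum over caps by Cauchy–Schwarz on the two $L^2$ factors. The result is
$$\theta^{11/8}(1+|\log\theta|)\,d^{-1/2}\Lambda^{1/2}\|w_1\|_S\|w_2\|_S\|v\|_{N^*}.\tag{5.6}$$
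This is summable in $d$. The term with all modulations at most $d$ tends to zero with $d$, since $v\in L^1L^2$.

b) If $|I|\le\epsilon^{1/2}$, the $L^1L^2$ bound suffices. Otherwise we use $\|\Phi_{\lambda_1}\|_{L^\infty}\lesssim\epsilon$ and $\|\partial_t^2\Phi_{\lambda_1}\|_{L^\infty}\le C(M)$ on $I$. Interpolation in time gives $\|w_1\|_{L^\infty}=o(1)$ on $I$. Consequently $\|w_1\|_{L^4(I)L^{16/3}}=o(1)$. For the free extension, $\|w_1(t)\|_{L^\infty}\le o(1)\langle\operatorname{dist}(t,I)\rangle^C$.

Fix a small $d$. By (5.6), the terms with all modulations at most $d$ contribute $O(d^{1/8})s_{\lambda_1}s_{\lambda_2}$. By (5.4), $\|Q_{>d}w_i\|_{L^2L^2}=o(1)$. It remains to pair $\mathcal N(w_1,w_2)$ with $Q_{>d}v$.

On $I$ we use $L^4L^{16/3}\times L^4L^{16/5}\times L^2L^2$. Outside $I$, the function $Q_{>d}v=-Q_{\le d}v$ decays rapidly in $L^2_x$ with the distance to $I$. Both regions contribute $o(1)s_{\lambda_2}$. Now let $d\to0$. ∎

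### 5.3. Proof of Proposition 4.1

The bound for $h$ is (5.3). We go through the terms of $f_\nu$.

**1. Terms with an elliptic factor.** These are $Y\cdot H$, and $A_{0,\lambda_1}\partial_t\Phi_{\lambda_2}$ with $\lambda_1>\nu/K$. The latter has the form in (5.2), up to a factor $O(K)$. Both are handled by (5.2) and (5.3).

**2. Null forms.** These are $\mathbb PJ$, and $A_{j,\lambda_1}\partial_j\Phi_{\lambda_2}$ with $\lambda_1>\nu/K$. In $\mathbb PJ$ we move the derivative to the factor of lower frequency, since $\mathbb P$ annihilates gradients. Both terms then have the form $O(K)\Lambda^{-1}\mathcal N(w_1,w_2)$. Lemma 5.1 and the summation rule apply.

What remains is the projection of
$$2a^\alpha\partial_\alpha\Phi=(a_j\omega_j-a_0)u-(a_j\omega_j+a_0)\bar u,\qquad a=A_\mu,\quad\mu\le\nu/K .$$
We show that it differs from its counterpart in (4.2) by $O((\mu/\nu)^{1/2}(g_\mu+r_\mu)s_{\approx\nu})$ in $N$. Summation in $\mu$ then gains $K^{-1/2}$. Take $\nu=1$.

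**3. Commutators.** Moving $P_1\mathbb P$ onto $u$ produces a commutator $[m(D),a^\alpha]$ with a smooth multiplier $m$. So does passing to the skew-adjoint part, because $\partial^ja_j=0$ gives
$$a_j\omega_j-\omega_ja_j=[a_j,|D|^{-1}]\,\omega_j|D| .$$
Such a commutator is an average of products of translates, with $a$ replaced by $\nabla a$. The field $\nabla a_j$ is still divergence free. So Lemma 5.1 a) applies to the spatial components, and (5.2) applies to $\nabla a_0$.

**4. The term with $\bar u$.** If $\bar u$ or the test function has modulation at least $1/100$, we use $\|a\|_{L^2L^\infty}\lesssim\mu^{1/2}g_\mu$. Otherwise $a$ has time frequency $\approx1$.

That part of $a_j$ has $L^2L^2$ norm $O(\mu^{1/2}r_\mu)$. That part of $a_0$ is controlled by its time derivative. It is the sum of a function of $L^2L^2$ norm $O(\mu^{-1/2}h_\mu)$ and two terms from the endpoints of $I$, of $L^1L^\infty$ norm $O(\mu h_\mu)$. Now (3.1) gives the desired bound. ∎

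## 6. The unitary renormalization

We now solve a linear equation at frequency $\approx1$. All operators in this section vanish on, and map to zero at, frequencies outside a fixed annulus.

**Proposition 6.1.** *Let $\mathcal Z(t)$ and $\mathcal B_{\mu,\theta}(t)$ be skew-adjoint operators, where $(\mu,\theta)$ runs over a finite set with $\mu\le1/4$ and $|\log\mu|^{-8}\le\theta\le1$. Put $d=\mu\theta^2$, and assume the following.*

*(i) $\tilde{\mathcal B}_{\mu,\theta}$ has time frequencies $|\tau|\approx d$, and $\|\mathcal B_{\mu,\theta}\|_{L^2}\le\theta^{1/4}d^{1/2}b_\mu$.*

*(ii) $\mathcal B_{\mu,\theta}$ is a sum of $O(\theta^{-3})$ terms $m_1(D)a(t,x)m_2(D)$. Here $|\partial^\alpha m_i|\lesssim\theta^{-|\alpha|}$, the coefficient $a$ has frequency $\approx\mu$, and*
$$\|a\|_{L^\infty L^\infty}\le C(E)\mu,\qquad\|a\|_{L^2L^\infty}\lesssim\theta^{-1}\mu^{1/2}b_\mu .$$

*Let $\Gamma^2=C(E)(1+\|b\|_{\ell^2}^2+\|\mathcal Z\|_{L^1})$, and let $f$ be supported in $I$. Then the solution of*
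$$\Big(\partial_t-i|D|-\sum\mathcal B_{\mu,\theta}-\mathcal Z\Big)w=f$$
*satisfies $\|w\|_S\lesssim\Gamma\|w(0)\|_{L^2}+\Gamma^2\|f\|_N$.*

*Proof.* **Step 1** (*The ordered product*). Let $\tilde\Psi_{\mu,\theta}$ be the primitive of $\tilde{\mathcal B}_{\mu,\theta}$ with time frequencies $\approx d$. It is skew-adjoint, and for a fixed real Schwartz function $k$,
$$\Psi_{\mu,\theta}(t)=\int k(dt')\,e^{it'|D|}\mathcal B_{\mu,\theta}(t-t')e^{-it'|D|}\,dt'.\tag{6.1}$$
Let $\Psi_d$ be the sum of the $\Psi_{\mu,\theta}$ with $\mu\theta^2=d$. By (i),
$$d^{1/2}\|\tilde\Psi_d\|_{L^2}+d^{-1/2}\|\partial_t\tilde\Psi_d\|_{L^2}\le\beta_d,\qquad\|\beta\|_{\ell^2}\lesssim\|b\|_{\ell^2}.$$
Define unitary operators by $\tilde{\mathcal O}_{\le d}=e^{\tilde\Psi_d}\tilde{\mathcal O}_{<d}$, starting from the identity. Let $\tilde{\mathcal O}$ be the full product.

For $\Omega_d=\partial_t\tilde{\mathcal O}_{\le d}\,\tilde{\mathcal O}_{\le d}^*$ we have
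$$\Omega_d=(\partial_te^{\tilde\Psi_d})e^{-\tilde\Psi_d}+e^{\tilde\Psi_d}\Omega_{d/2}e^{-\tilde\Psi_d}.$$
By unitarity, at each time,
$$\|\Omega_d\|\le\sum_{d'\le d}\|\partial_t\tilde\Psi_{d'}\|,\qquad\|\Omega_d-\Omega_{d/2}-\partial_t\tilde\Psi_d\|\le2\|\tilde\Psi_d\|\sum_{d'\le d}\|\partial_t\tilde\Psi_{d'}\| .$$
Therefore $\Omega=\partial_t\tilde{\mathcal O}\,\tilde{\mathcal O}^*$ satisfies
$$\Big\|\Omega-\sum\tilde{\mathcal B}_{\mu,\theta}\Big\|_{L^1}\lesssim\sum_{d'\le d}(d'/d)^{1/2}\beta_d\beta_{d'}\lesssim\|b\|_{\ell^2}^2 .$$
So the homogeneous equation is solved by the unitary family $U=e^{it|D|}\tilde{\mathcal O}\mathcal V$. Here $\mathcal V$ is the unitary flow generated by $\tilde{\mathcal O}^*(\tilde{\mathcal Z}+\sum\tilde{\mathcal B}_{\mu,\theta}-\Omega)\tilde{\mathcal O}$, and $\|\partial_t\mathcal V\|_{L^1}\lesssim\Gamma^2$.

Unitarity also gives
$$\|\tilde{\mathcal O}(\cdot+t')-\tilde{\mathcal O}\|_{L^2}\lesssim\sum_d\beta_d\min(d^{-1/2},|t'|d^{1/2})\lesssim\Gamma|t'|^{1/2},$$
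$$\|\mathcal V(\cdot+t')-\mathcal V\|_{L^2}^2\le2|t'|\,\|\partial_t\mathcal V\|_{L^1}.$$
Hence multiplication by $\tilde{\mathcal O}\mathcal V$ or by its adjoint, acting on $\tilde w$, has norm $O(\Gamma)$ on $N^*$.

**Step 2** (*A Strichartz bound for $\mathcal O$*). We claim that
$$\|e^{it|D|}\tilde{\mathcal O}(t)w_0\|_{L^2\mathcal M_\nu}\le C(E)\nu^{-1}\|w_0\|_{L^2},\qquad\nu\le1.\tag{6.2}$$
Let $\Pi(D)$ be a unit frequency cutoff equal to $1$ on our annulus. It commutes with all the operators above. By the $TT^*$ argument, it suffices to show that
$$\big\|e^{it|D|}\tilde{\mathcal O}(t)\Pi(D)\tilde{\mathcal O}(t')^*e^{-it'|D|}\big\|_{\mathcal M^*_\nu\to\mathcal M_\nu}\le C(E)\langle\nu^2T\rangle^{-17/16},\qquad T=|t-t'|.$$
We may assume $\nu^2T\ge2$. Factor $\tilde{\mathcal O}=\tilde{\mathcal O}_>\tilde{\mathcal O}_\le$ at $d=T^{-10}$.

In the low factor we have $\mu\lesssim T^{-5}$. By (ii), $\|\partial_t\tilde{\mathcal O}_\le\|_{L^\infty}\le C(E)T^{-4}$. So $\tilde{\mathcal O}_\le(t)\tilde{\mathcal O}_\le(t')^*$ may be replaced by the identity, with an $L^2$ error of $C(E)T^{-3}$. What remains is
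$$\mathcal O_>(t)\,e^{i(t-t')|D|}\Pi(D)\,\mathcal O_>(t')^* .$$
By (3.3), it now suffices to bound $\mathcal O_>(t)$ on $\mathcal M_\nu$ by $C(E)(\nu^2T)^{1/32}$.

Each term in the integrand of (6.1) is a bilinear multiplier applied to $a$ and to the input. Its symbol is
$$e^{it'(|\xi+\eta|-|\xi|)}m_1(\xi+\eta)m_2(\xi),\qquad|\eta|\approx\mu .$$
Each derivative in $\xi$ or in $\eta/\mu$ costs $\theta^{-1}+\mu|t'|$. Commuting with $x_j$ differentiates the symbol in $\xi_j$. Expand the symbol in a Fourier series in $\eta/\mu$, and recall that $d=\mu\theta^2$. We obtain
$$\|\operatorname{ad}_{x_j}^n\Psi_{\mu,\theta}(t)\|\le C(E)\theta^{-C},\qquad n\le5 .$$

The factor $\mathcal O_>$ involves $O(\log^2T)$ pairs $(\mu,\theta)$, and each has $\theta^{-1}\lesssim\log^8T$. The Leibniz rule, Duhamel's formula for the exponentials, and unitarity then give
$$\|\operatorname{ad}^5_{x_j}\mathcal O_>(t)\|\le C(E)\log^CT .$$
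If two cubes $q,q'$ of side $\nu^{-1}$ are not adjacent, they are separated in some coordinate $x_j$. Writing $(x_j-x_j')^{-5}$ as a Laplace transform, we get
$$\|1_q\mathcal O_>1_{q'}\|\le C(E)\operatorname{dist}(q,q')^{-5}\log^CT .$$
Summing over cubes, the norm of $\mathcal O_>$ on $\mathcal M_\nu$ is at most $C(E)(1+\nu\log^CT)\le C(E)(\nu^2T)^{1/32}$. This proves (6.2).

**Step 3** (*The homogeneous flow*). Let $\vartheta\ge\nu^{1/4}$ and $\kappa\in\mathcal K_\vartheta$. Commuting $P_\kappa$ with a coefficient $a$ gains $\mu/\vartheta$. By (ii), (6.1) and unitarity,
$$\|[P_\kappa,\tilde{\mathcal O}]\|_{L^2}\le\sum_{\mu,\theta}\|[P_\kappa,\tilde\Psi_{\mu,\theta}]\|_{L^2}\lesssim\vartheta^{-1}\sum_{\mu,\theta}\theta^{-C}\mu^{1/2}b_\mu\lesssim\vartheta^{-1}\|b\|_{\ell^2}.$$
Square summation over $\kappa$ costs $\vartheta^{-3/2}$, and $\vartheta^{-5/2}\le\nu^{-1}$. So we may replace $P_\kappa Uw_0$ by $e^{it|D|}\tilde{\mathcal O}P_\kappa\mathcal Vw_0$.

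Divide $\mathbb R$ into $O(\Gamma^2)$ intervals, on each of which $\|\partial_t\mathcal V\|_{L^1}\le1$. On each interval apply (6.2) and Minkowski's inequality. Square summing over the intervals, and enlarging $C(E)$, we obtain
$$\|Uw_0\|_S\lesssim\Gamma\|w_0\|_{L^2}.\tag{6.3}$$

**Step 4** (*The inhomogeneous term*). We argue by duality, in the spirit of the $U^2$–$V^2$ method of [KoT]. Let $z(t)=\int_0^tU^*f$. By Step 1, for each test function $v$,
$$\Big|\int\langle U^*f,\tilde v\rangle\,dt\Big|\lesssim\Gamma\|f\|_N\|v\|_{N^*}.\tag{6.4}$$

Taking $\tilde v=1_{[0,t]}v_0$ bounds $z$ in $L^\infty L^2$. Taking $\tilde v(t)=\int_{t-t'}^t\psi$, for which $\|v\|_{N^*}\lesssim|t'|^{1/2}\|\psi\|_{L^2L^2}$, bounds the increments of $z$. By Step 1 again, $\|Uz\|_{N^*}\lesssim\Gamma^2\|f\|_N$.

For the remaining part of the $S$ norm, let $\psi=(\psi_\kappa)$ belong to $L^2_t\ell^2_\kappa\mathcal M_\nu^*$. Use (6.4) with $\tilde v(t)=\int_t^\infty U^*\sum_\kappa P_\kappa\psi_\kappa$. By the dual of (6.3), the increment of $\tilde v$ over any interval is at most $C\Gamma\nu^{-1}$ times the norm of $\psi$ on that interval. Hence $\|v\|_{N^*}\lesssim\Gamma\nu^{-1}\|\psi\|$, which completes the proof. ∎

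## 7. The low frequency potential and the second null structure

Fix $\lambda$, and write $y=y_\lambda$.

**Proposition 7.1.** *Assume (4.1), and let $C\le R_0\le C(E,M)$. On $I$ there is a decomposition*
$$\mathcal A[A_{\le\lambda/K}]=\sum\mathcal B_{\mu,\theta}+\mathcal Z+\mathcal R .$$
*After rescaling to $\lambda=1$, the operators $\mathcal B_{\mu,\theta}$ satisfy (i) and (ii) of Proposition 6.1, with $b_\mu=Cg_\mu$ and $\mu\le1/K$. Further,*
$$\|\mathcal Z\|_{L^1}\lesssim y\log R_0,\qquad\|1_I\mathcal R\|_{S\to N}+\|1_I\mathcal R^*\|_{S\to N}\lesssim yR_0^{-c}+o(1).$$

*Proof of Proposition 4.2.* Take skew-adjoint parts in this decomposition. Proposition 6.1 then applies, with $\Gamma^2\le C(E)y\log R_0$. It gives an extension of $u_\lambda|_I$ to $\mathbb R$, whose $S$ norm controls that of the free extension. Thus
$$s_\lambda\lesssim\Gamma\|u_\lambda(0)\|_{L^2}+\Gamma^2\|f_\lambda\|_N+\Gamma^2\big(yR_0^{-c}+o(1)\big)s_\lambda .$$
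Choose $R_0=(C(E)y)^C$ with large constants, and absorb the last term. ∎

*Proof of Proposition 7.1.* Very low frequencies satisfy $\|A_{\le\mu}\|_{L^1(I)L^\infty}\le1$. We put them, multiplied by $1_I$, into $\mathcal Z$. Finitely many frequencies $\mu\le\lambda/K$ remain.

**Step 1** (*Angles and modulations*). Let $\hat P_\kappa$ be an angular cutoff equal to $1$ within distance $20\theta$ of $\kappa$, and vanishing beyond $40\theta$. For $a$ at frequency $\mu$, put
$$\mathcal A^\pm_{\le\theta}[a]=\sum_{\kappa\in\mathcal K_\theta}\mathcal A[\hat P_{\pm\kappa}a]P_\kappa .$$
Then $\mathcal A^\pm_{\le1/8}=\mathcal A$. The summands are almost orthogonal, so by (N2), at each time,
$$\|\mathcal A^\pm_{\le\theta}[a]\|\lesssim\sup_m\big(\theta\|ma_j\|_{L^\infty}+\|ma_0\|_{L^\infty}\big).\tag{7.1}$$
Here $m$ runs over $\theta$-multipliers.

Let $Q^{\rm far}_\theta=1-Q^+_{\le\mu\theta^2}-Q^-_{\le\mu\theta^2}$. For $\theta\le1/8$ define
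$$\mathcal B_\theta[a]=\sum_\pm\big(\mathcal A^\pm_{\le\theta}-\mathcal A^\pm_{\le\theta/2}\big)[Q^\pm_{\le\mu\theta^2}a],\qquad\mathcal Z_\theta[a]=\sum_\pm\mathcal A^\pm_{\le\theta/2}[Q^\pm_{\mu\theta^2}a].$$
Also let $\mathcal Z_{1/4}[a]=\mathcal A[Q^{\rm far}_{1/8}a]$. Telescoping gives $\mathcal A[a]=\sum_\theta\mathcal B_\theta[a]+\sum_\theta\mathcal Z_\theta[a]$.

In $\mathcal B_{\mu,\theta}:=\mathcal B_\theta[A_\mu]$, the direction of the input and $\pm$ the direction of $A_\mu$ are at distance between $9\theta$ and $42\theta$. By (5.5), $\tilde{\mathcal B}_{\mu,\theta}$ has time frequencies $\approx d=\mu\theta^2$.

Use (7.1) and Bernstein's inequality. For $A_j$ we start from $L^2L^8$ and (3.4), and for $A_0$ from $L^2L^2$. This gives
$$\|\mathcal B_{\mu,\theta}\|_{L^2}\lesssim\mu^{1/2}\big(\theta^{11/8}|\log\theta|\,s_\mu+\theta^{3/2}h_\mu\big)\lesssim\theta^{1/4}d^{1/2}g_\mu .$$
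So (i) holds. The same bounds and (2.2) give (ii).

The terms with $\theta<|\log(\mu/\lambda)|^{-8}$ go into $\mathcal R$. By (3.5), their total contribution is $O(M/\log K)=o(1)$.

**Step 2** (*A bound for $\mathcal Z_\theta$*). From now on we rescale so that $\mu=1$, and we substitute the equations (2.1) for $A_1$. The sources of the $\mathcal Z_\theta[A_1]$ are thus bilinear expressions, multiplied by $1_I$.

On a cap of size $\theta$, the operator $e^{it|D|}$ maps $L^p$ to $L^\infty$ with norm $O(\theta^{3/p}\langle\theta^2t\rangle^C)$. So $Q^\pm_{\theta^2}$ and $\theta^2\Box^{-1}Q^\pm_{\theta^2}$ act there as time convolutions of operators $L^p\to L^\infty$, with norms dominated by $\theta^{3/p}\theta^2\langle\theta^2t\rangle^{-2}$ uniformly in the cap. The same holds for $Q^{\rm far}_{1/8}$ and $\Box^{-1}Q^{\rm far}_{1/8}$, with $\theta\approx1$. By (7.1),
$$\begin{aligned}\|\mathcal Z_\theta[\Box^{-1}f]\|_{L^1}&\lesssim\theta^{3/p-1}\big\|\sup_\kappa\|f_\kappa\|_{L^p}\big\|_{L^1_t},\\ \|\mathcal Z_\theta[\Delta^{-1}f]\|_{L^1}&\lesssim\theta^{3/p}\|f\|_{L^1L^p}.\end{aligned}\tag{7.2}$$
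The first line is for the components $A_j$, and the second for $A_0$. Here $f_\kappa$ is $f$, or any part of $f$ which contains all that contributes to the cap $\kappa$ at the given modulation.

Three kinds of terms are immediate.

* The terms $Y\cdot H$, and $A_{0,\lambda_1}\partial_t\Phi_{\lambda_2}$ with $\lambda_1\ge\lambda_2/16$. Take $p=2$. By (5.2) and (5.3), their total over all $\mu,\theta$ is $o(1)$.
* The part of $J_0$ with input frequencies $\nu\le\lambda_2\le16$, in either order. Take $p=8$ and use $L^2L^\infty\times L^2L^8$. We get $\theta^{3/8}\nu^{1/2}s_\nu s_{\lambda_2}$.
* The term $A_{0,\nu}\partial_t\Phi_{\lambda_2}$ with $\nu<\lambda_2/16$. By (5.4), $\|A_{0,\nu}\|_{L^{5/4}L^\infty}\lesssim\nu^{1/5}r_\nu$. Place the other factor in $L^5L^{20/7}$, and take $p=20/7$. We get $\theta^{1/20}\nu^{1/5}r_\nu s_{\lambda_2}$.

**Step 3** (*Low-high null forms*). Consider $\mathbb PJ$ and $A_j\partial_j\Phi$ with input frequencies $\nu\le\lambda_2\le16$, in either order. They are bounded multiples of $\nu^{-1}\mathcal N(w_1,w_2)$, where $w_1$ has frequency $\nu$. We attach the factor $1_I$ to $w_2$.

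Suppose that both inputs have modulation at most $d$, where $d\ge\theta^2$. Put $\theta'=\min(1,(d/\nu)^{1/2})$. By (N1), only $O(1)$ input caps of size $\theta'$ contribute to a given output cap. So by (N2), $f_\kappa$ gains a factor $\theta'$. There are three cases, in which we suppress the powers of $|\log\theta|$ coming from (3.4).

(a) *Both modulations are at most $d=\theta^2$.* Use $L^2L^\infty\times L^2L^8$ and $p=8$. We get
$$\theta^{-5/8}\min(\nu^{1/2},\theta)\,s_\nu s_{\lambda_2}\le\theta^{1/8}\nu^{1/8}s_\nu s_{\lambda_2}.$$

(b) *The larger modulation, $d>\theta^2$, falls on $w_2$.* Use $L^2L^\infty\times L^2L^2$ and $p=2$. We get
$$\theta^{1/2}\sum_{d>\theta^2}\min\big(1,(\nu/d)^{1/2}\big)s_\nu s_{\lambda_2}\lesssim\theta^{1/4}\nu^{1/8}s_\nu s_{\lambda_2}.$$

(c) *The larger modulation, $d>\theta^2$, falls on $w_1$.* Here we use the equation for $w_1$ once more. The kernel bound of Step 2 and (5.4) give
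$$\theta'\nu^{-1}\big\|\sup_m\|mQ_dw_1\|_{L^\infty}\big\|_{L^{5/4}_t}\lesssim\theta'\nu^{-1}d^{-1}(\nu^4\theta'^3)^{7/20}\nu^{4/5}r_\nu ,$$
where $m$ runs over $\theta'$-multipliers. The right side equals $\nu^{1/5}r_\nu\min(\theta'^{1/20},\nu/d)$, which is summable in $d$. Place $w_2$ in $L^5L^{20/7}$ and take $p=20/7$. We get $\theta^{1/20}\nu^{1/5}r_\nu s_{\lambda_2}$.

All the bounds of Steps 2 and 3 are summable in $\theta$. After undoing the scaling, their total is at most
$$o(1)+C\sum_{\mu\le\lambda/K}\ \sum_{\nu\le16\mu}(\nu/\mu)^{1/8}(s_\nu+r_\nu)s_{\approx\mu}\lesssim y .$$
These terms go into $\mathcal Z$.

**Step 4** (*High-high interactions*). Now let $\lambda_1\approx\lambda_2\approx R>16$. The spatial sources have the form $R^{-1}\mathcal N(w_1,w_2)$. We suppress the factor $s_{\lambda_1}s_{\lambda_2}$.

If both input modulations are at most $\theta^2$, use (N2), (3.2) and $p=4$. This gives $\theta^{3/4}\log^2\theta$. If the larger one is $d>\theta^2$, the argument for (5.6) bounds $f_\kappa$ in $L^1L^2$, with total $O(R^{-1/2})$ after summation in $d$. For $J_0$, (3.2) and $p=4$ give $\theta^{3/4}$. In all cases,
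$$\|\mathcal Z_\theta\|_{L^1}\lesssim\theta^{1/2}s_{\lambda_1}s_{\lambda_2}.\tag{7.3}$$

The term $A_j\partial_j\Phi=\partial_j(A_j\Phi)$ also has $L^1L^4$ norm $O(R^{-1})$, which gives the bound $\theta^{-1/4}R^{-1}$. The geometric mean with (7.3) is $\theta^{1/8}R^{-1/2}$. This term goes into $\mathcal Z$.

The part of the current $J_\alpha$ with $R\le R_0$ also goes into $\mathcal Z$. By (7.3) it contributes $O(y\log R_0)$.

The part with $R>R_0$ goes into $\mathcal R$. By Lemma 7.2 below, it contributes at most
$$C\sum_{R>R_0}R^{-c}\sum_{\mu\le\lambda/K}s^2_{\approx R\mu}\lesssim yR_0^{-c}+K^{-c}M^2 .$$
Indeed, the inner sum is $O(y)$ when $R\ll K$, and it is always $O(M^2)$. ∎

It remains to prove the estimate which uses the cancellation between $A_0$ and $A_j$.

**Lemma 7.2.** *Let $\mu=1$, let $\lambda_1\approx\lambda_2\approx R$ be large, and let $J_\alpha$ denote the part of $1_IP_1J_\alpha$ with these input frequencies. Put $a=(\Delta^{-1}J_0,\Box^{-1}\mathbb PJ)$. Let $w_3,w_4$ be $+$ waves, one of them supported in $I$. If one has unit norm in $S$ and the other has unit norm in $N^*$, then*
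$$\Big|\int\Big\langle\sum_\theta\mathcal Z_\theta[a]w_3,w_4\Big\rangle dt\Big|\lesssim R^{-c}s_{\lambda_1}s_{\lambda_2}.$$

*Proof.* Normalize $s_{\lambda_1}=s_{\lambda_2}=1$. The current is a sum of terms $R^{-1}P_1(w_1\,\ell^\pm_\alpha w_2)$, and $\|J_\alpha\|_{L^2L^2}\lesssim R^{-1/2}$ by (3.1).

**Step 1** (*Removing the angular localization*). Let $\theta_0\approx R^{-\gamma}$, with $\gamma>0$ small. By (7.3), the terms with $\theta\le\theta_0$ contribute $O(\theta_0^{1/2})$. For the others,
$$\sum_{\theta>\theta_0}\mathcal Z_\theta[a]=\mathcal A[Q^{\rm far}_{\theta_0}a]-\sum_\pm\sum_{\theta_0<\theta\le1/8}\big(\mathcal A-\mathcal A^\pm_{\le\theta/2}\big)[Q^\pm_{\theta^2}a].$$
By (5.5), each subtracted term satisfies the hypothesis of (3.5) with $d=\theta^2$. Its $L^2$ norm is $O(\theta^{-2}R^{-1/2})$. So these terms contribute $O(\theta_0^{-3}R^{-1/2})$.

We are left with $\mathcal A[Q^{\rm far}_{\theta_0}a]$. The multipliers which map $J_\alpha$ to $Q^{\rm far}_{\theta_0}a$ are convolutions with measures of mass $O(\theta_0^{-C})$. It therefore suffices to prove the bound $\theta_0^{-C}R^{-1/16}$, and then to choose $\gamma$ small.

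**Step 2** (*Reduction to low modulations*). Let $\delta\approx R^{-1/4}$. If $\lambda\le\delta^{-1}$, use (3.1) with $J_\alpha\in L^2L^2$ and with the $S$ function in $L^2\mathcal M_1$. This gives $\theta_0^{-C}R^{-1/2}\lambda^{1/2}$, which suffices. So let $\lambda>\delta^{-1}$.

If $w_1$ or $w_2$ has modulation above $\delta$, then $\|J_\alpha\|_{L^1L^2}\lesssim R^{-1/2}\delta^{-1/2}$. If $w_3$ or $w_4$ does, we place it in $L^2L^2$ and obtain the same factor. So we may apply $Q_{\le\delta}$ to all four waves. Then the time frequency of $J_\alpha$ is $O(1)$, which forces $w_1$ and $w_2$ to have opposite signs.

Decompose all four waves into caps of size $\delta$. Since $R^{-1},\lambda^{-1}\lesssim\delta$, the caps of $w_1$ and $w_2$ are essentially antipodal, and those of $w_3$ and $w_4$ essentially coincide. Let $\rho_\kappa$ and $\rho'_{\kappa'}$ be the resulting pieces of $R^{-1}\tilde P_1(w_1w_2)$ and $\tilde P_1(w_3\bar w_4)$. We index them by the directions $\kappa$ and $\kappa'$ in $\ell^\pm=(1,\pm\omega)$ and $\ell^+=(1,\omega)$, acting on $w_2$ and $w_3$.

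By (3.2) and the square sum in the $S$ norm,
$$\sum_\kappa\|\rho_\kappa\|_{L^1L^4}\lesssim1,\qquad\sup_t\sum_{\kappa'}\|\rho'_{\kappa'}(t)\|_{L^1}\lesssim1.\tag{7.4}$$
The cutoff $Q_{\le\delta}$ does no harm in the first bound, since $\|Q_{>\delta}w_i\|^2_{L^2L^2}\lesssim\delta^{-1}\le R$. Taylor expansion shows that the Fourier supports of $\rho_\kappa$ and $\rho'_{\kappa'}$ lie in
$$|\tau-\kappa\cdot\eta|\lesssim\delta\qquad\text{and}\qquad|\tau-\kappa'\cdot\eta|\lesssim\delta,$$
respectively. By (7.4), we may replace the symbols $\pm\omega$ and $\omega$ by the constants $\kappa$ and $\kappa'$, with error $O(\delta\theta_0^{-C})$.

**Step 3** (*The cancellation*). The form is now a sum of pairings of $\rho_\kappa$ with $\rho'_{\kappa'}$. The multiplier is $Q^{\rm far}_{\theta_0}P_1$ times
$$\frac1{|\eta|^2}+\frac{\kappa\cdot\kappa'-|\eta|^{-2}(\kappa\cdot\eta)(\kappa'\cdot\eta)}{\tau^2-|\eta|^2}=\frac{\tau(\tau-\kappa\cdot\eta)+(\kappa\cdot\eta)(\tau-\kappa'\cdot\eta)-\frac12|\kappa-\kappa'|^2|\eta|^2}{|\eta|^2(\tau^2-|\eta|^2)} .$$
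The first fraction on the left comes from $a_0$, and the second from $a_j$.

The factors $\tau-\kappa\cdot\eta$ and $\tau-\kappa'\cdot\eta$ act on $\rho_\kappa$ and $\rho'_{\kappa'}$ as $\delta$ times an average of translations along a null line. These averages preserve (7.4). So the first two terms of the numerator contribute $O(\delta\theta_0^{-C})$.

For the third term, the two support conditions confine $\eta$ to the slab $|(\kappa-\kappa')\cdot\eta|\lesssim\delta$. At frequency $O(1)$, a smooth cutoff to this slab maps $L^4$ to $L^\infty$ with norm $O((\delta/|\kappa-\kappa'|)^{1/4})$. The factor $|\kappa-\kappa'|^2$ absorbs the denominator. By (7.4), this term contributes $O(\delta^{1/4}\theta_0^{-C})$, as required. ∎

## 8. The analysis in light cones

### 8.1. Proof of Proposition 4.4

Suppose that the statement fails for a sequence of data with $\eta'\to0$. By Lemma 2.1 a), $\Phi_n$ is bounded in $L^4$ and $\nabla\Phi_n$ is bounded in $L^2$. Apply (Q4), after extension by reflection and cutoff in the case of a ball. We find a point of the domain and a scale $r_n\le R_n$ at which the rescaled fields have a nonzero weak limit $(A,\phi)$.

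Along a subsequence, the spheres centered at the origin converge either to concentric spheres or to parallel hyperplanes. We call these the leaves, and denote their normal by $\partial_r$. The limiting domain is a ball, a half-space or $\mathbb R^4$, and its boundary is a leaf. In the limit, $A$ is Coulomb with $\|A\|_{L^4}\le\epsilon_0$, the Gauss law holds, and $\mathsf n_0=0$.

If the leaves are spheres, the term $|x|^{-2}|\phi|^2$ forces $\phi=0$. If they are hyperplanes, then $|\phi|$ is constant along them and lies in $L^4$. So again $\phi=0$.

Since $\mathsf n_0=0$, the spatial curvature is $dr\wedge\beta$, with $\beta$ tangential, and the electric field is $-\beta$. On almost every leaf, $A$ restricts to a flat $H^1_{loc}$ connection and $\beta\in L^2$. The Bianchi identity and the Gauss law say that $\beta$ is covariantly closed and coclosed on the leaf.

The leaf is three dimensional and simply connected, so the flat connection is trivial in an $H^2_{loc}$ gauge. Thus $\beta$ is an $L^2$ harmonic $1$-form on $\mathbb S^3$ or $\mathbb R^3$, and it vanishes. Hence $F=0$. Lemma 2.1 a), which holds on a half-space by reflection, gives $A=0$. This is a contradiction. ∎

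### 8.2. Two lemmas on Yang–Mills fields

**Lemma 8.1.** *Let $\mathsf g$ be a smooth Lorentzian metric on $[-1,1]\times\overline{B_1}$, with coordinates $(s,y)$ and with $\partial_s$ timelike. There is $\epsilon_1>0$, depending on the ellipticity bounds of $\mathsf g$, with the following property. Let $A_n$ be smooth connections whose curvatures satisfy*
$$\sup_s\|(F_{n,ij})\|^2_{L^2(B_1)}\lesssim\epsilon_1,\qquad F_{n,sj}\to0\ \text{in }L^2,\qquad\mathbf D^\alpha F_{n,\alpha\beta}\to0\ \text{in }L^2L^{4/3}.$$
*Then, in suitable gauges and along a subsequence, $A_n$ converges to a weak Yang–Mills solution $A=A_j(y)dy^j\in H^1$. Locally, $A_n\to A$ in $L^2H^1$ and $F_n\to F$ in $L^2$. Also $A_{n,j}(0)\rightharpoonup A_j$ in $H^1(B_1)$.*

*Proof.* By Lemma 2.1, there is a gauge which is Coulomb on every slice. In this gauge
$$\|A_{n,j}\|_{L^\infty H^1}\lesssim\sqrt{\epsilon_1},\qquad A_{n,s}\to0\ \text{in }L^2H^1,\qquad\partial_sA_{n,j}\to0\ \text{in }L^2 .$$
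So a subsequence converges in $L^2$, and weakly in $H^1$ on each slice, to a limit $A(y)$. This limit solves the equation weakly.

Let $b=(A_{n,j}-A_j)dy^j$, and let $F_n'$ be the spatial part of $F_n$. Test the equation for $A_n$ with $\zeta^2b$, where $\zeta$ is a cutoff. Up to an error which is $o(1)$ in $L^2$, the covariant exterior derivative of $\zeta^2 b$ is $\zeta^2(F_n'-F+\frac12[b\wedge b])$. This tends weakly to zero, so
$$\int\zeta^2\big\langle F'_n-F,\ F'_n-F+\tfrac12[b\wedge b]\big\rangle_{\mathsf g}\to0 .$$
Since $\partial_s$ is timelike, $\mathsf g$ is positive definite on forms with no $ds$ component. Hence
$$\|\zeta(F_n'-F)\|_{L^2}\lesssim\sqrt{\epsilon_1}\,\|\zeta b\|_{L^2L^4}+o(1).$$
Since $\operatorname{div}b=0$, we also have
$$\|\zeta b\|_{L^2H^1}\lesssim\|\zeta(F_n'-F)\|_{L^2}+\sqrt{\epsilon_1}\,\|\zeta b\|_{L^2L^4}+o(1).$$
For small $\epsilon_1$, both left sides tend to zero. ∎

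The next lemma rules out self-similar solutions, a fact first proved in [OT4]. We give a short proof by the logarithmic convexity method of [AN].

**Lemma 8.2.** *A smooth Yang–Mills connection on the open ball $B_1\subset\mathbb R^4$ with $\int(1-r)^{-1}|\iota_{\partial_r}F|^2<\infty$ is flat.*

*Proof.* Use the conformal coordinates $s=\log r<0$ on $\mathbb R\times\mathbb S^3$, and the radial gauge. Let $e=\partial_sA$, and let $b$ be the Hodge dual on $\mathbb S^3$ of the tangential curvature. The Yang–Mills equation and the Bianchi identity read
$$\partial_s(e\pm b)=\pm\operatorname{curl}_A(e\pm b).$$
The operator $\operatorname{curl}_A$ is symmetric on $L^2(\mathbb S^3)$. So $\langle e+b,e-b\rangle$ is constant in $s$, and letting $s\to-\infty$ gives $\|e\|=\|b\|$.

The hypothesis says that $\int_{-1}^0\|e\|^2|s|^{-1}ds<\infty$. By (Q2), $\|F(s)\|_{L^\infty}\lesssim|s|^{-3/2}$ near $s=0$.

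Let $w=e\pm b$. The derivative of $\operatorname{curl}_A$ in $s$ has norm $O(\|e\|_{L^\infty})$. Differentiating twice and using Cauchy–Schwarz gives, wherever $w\ne0$,
$$\partial_s^2\log\|w\|^2\ge-C\|e\|_{L^\infty}.$$
The function $|s|^{-3/2}$ can be integrated twice up to $s=0$. So if $w(s_0)\neq0$, then $\|w\|$ is bounded below on $[s_0,0)$. This contradicts the hypothesis, since $\|w\|\le2\|e\|$. ∎

### 8.3. Proof of Proposition 4.3

The scheme is that of [ST, OT1, OT4]. Constants may depend on the bounds in Lemma 2.3. We assume that there is no bubbling. Let $t_n$ be any sequence tending to the limit. We show that, along a subsequence,
$$q(t_n)\to0,\qquad q(t)=\int_{B_t}\big(\mathsf n+t^{-2}|\phi|^2\big)+\int_{B_{t/2}}T_{00}.$$
By Hardy's inequality on $B_{t/2}$, this proves the proposition.

**Step 1** (*A monotonicity formula*). For $a\ge0$ let
$$t_a=t+a,\qquad\rho=(t_a^2-|x|^2)^{1/2},\qquad X=\rho^{-1}(t_a\partial_t+x\cdot\nabla),\qquad\Pi_\alpha=t_a^{-1}\mathbf D_\alpha(t_a\phi).$$
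Replacing $\mathbf D\phi$ by $\Pi$, and $W$ by $W+t_a^{-2}|\phi|^2$, changes the Lagrangian by $-\partial_t(|\phi|^2/2t_a)$. Let $\tilde T$ be the tensor $T$ after the same replacements.

In terms of the field $t_a\phi$, the new Lagrangian depends explicitly on time. Noether's identity gives $\partial^\alpha\tilde T_{\alpha j}=0$ and
$$\partial^\alpha\tilde T_{\alpha0}=t_a^{-1}\big(\langle\Pi_\alpha,\Pi^\alpha\rangle+\langle\phi,\nabla W\rangle+4t_a^{-2}|\phi|^2\big).$$
Since $\partial_\alpha X_\beta=\rho^{-1}(m_{\alpha\beta}+X_\alpha X_\beta)$, we obtain
$$\partial^\alpha(\tilde T_{\alpha\beta}X^\beta)=\rho^{-1}\big(|\iota_XF|^2+|\Pi_X|^2+\langle\phi,\nabla W\rangle-4W\big).$$
Here $|\iota_XF|^2\geq 0$, because $\iota_XF$ is orthogonal to the timelike vector $X$. The last two terms cancel in case (C∞). In case (C0) their sum is $O(1+|\phi|^3)$, and $\|\rho^{-1}\|_{L^4(B_t)}\lesssim(t/a)^{1/2}$.

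Let $\mathcal E_a(t)=\int_{B_t}\tilde T(X,\partial_t)$. With $\varpi=(t_a+|x|)^{1/2}(t_a-|x|)^{-1/2}\ge1$, its density is
$$\tfrac12\varpi\,\tilde T(L,\partial_t)+\tfrac12\varpi^{-1}\tilde T(\partial_t-\partial_r,\partial_t).\tag{8.1}$$
Both terms are nonnegative. Moreover $\tilde T(L,\partial_t)\approx\mathsf n+t_a^{-2}|\phi|^2$ and $\tilde T_{00}\approx T_{00}+t_a^{-2}|\phi|^2$. In particular, $\mathcal E_a(a)\lesssim1$, and $q(t)\lesssim\mathcal E_a(t)$ for $a\le t$.

Integrating over the cone gives, for $t'<t''$,
$$\mathcal E_a(t'')+\int_{t'}^{t''}\!\!\int_{B_t}\rho^{-1}\big(|\iota_XF|^2+|\Pi_X|^2\big)\le\mathcal E_a(t')+C(1+t''/a)^{1/2}\mathcal F^*(t',t'').\tag{8.2}$$
Here $\mathcal F^*=\mathcal F$ in case (C∞), and $\mathcal F^*=\mathcal F+t''$ in case (C0).

**Step 2** (*Choice of a scale*). By Lemma 2.3, we can choose $a_n$ with $a_n/t_n\to0$ so slowly that
$$(t_n/a_n)^{1/2}\mathcal F^*(a_n,t_n)\to0.\tag{8.3}$$
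By (8.2), $\mathcal E_{a_n}$ is bounded on $[a_n,t_n]$, and so is the space-time integral. By pigeonholing, there is $\varrho_n\in[(a_nt_n)^{1/2},t_n/4]$ such that the integral over $[\varrho_n,4\varrho_n]$ tends to zero.

Rescale $\varrho_n$ to $1$. We obtain solutions on $\mathcal C=\{1<t<4,\ |x|<t\}$, with potentials $W_n\ge0$ and with $\langle\phi,\nabla W_n\rangle-4W_n\to0$ in $L^1$. From now on, $X$ and $\Pi$ are taken with $a=0$. We have $\iota_XF\to0$ and $\Pi_X\to0$ in $L^2_{loc}(\mathcal C)$.

**Step 3** (*The Higgs field vanishes*). The functions $\psi_n=t|\phi_n|$ are bounded in $H^1(\mathcal C)$. A subsequence converges weakly, and in $L^2$, to some $\psi$. Since $|X\psi_n|\le t|\Pi_X|$, the limit depends only on $y=x/t$. Since the flux tends to zero, $\psi\in H^1_0(B_1)$.

The equation for $\phi$ gives
$$\tfrac12\partial^\alpha\big(t^{-2}\partial_\alpha\psi_n^2\big)=\langle\Pi_\alpha,\Pi^\alpha\rangle+\langle\phi,\nabla W_n\rangle+2t^{-2}|\phi|^2.\tag{8.4}$$
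Locally in $\mathcal C$, the quantity $\langle\Pi_\alpha,\Pi^\alpha\rangle+2|\Pi_X|^2$ is comparable to $\sum_\alpha|\Pi_\alpha|^2$. So in the limit the left side of (8.4) is nonnegative, that is,
$$\big((\delta_{ij}-y_iy_j)\partial_i\partial_j-4y\cdot\nabla\big)\psi^2\ge0 .$$
This operator is the Laplacian of a hemisphere of $\mathbb S^4$. Hence the spherical means of $\psi^2$ are nondecreasing in $|y|$. They vanish at $|y|=1$, so $\psi=0$.

Testing (8.4) with nonnegative cutoffs now shows that
$$|\mathbf D\phi|^2+|\phi|^2+W_n\to0\quad\text{in }L^1_{loc}(\mathcal C).$$

**Step 4** (*Choice of a time*). Let $\gamma_n\to0$ slowly enough that
$$k_n(t)=\int_{|x|<t-\gamma_n}\big(|\iota_XF|^2+|\mathbf D\phi|^2+|\phi|^2+W_n\big)\,dx$$
tends to zero in $L^1(3/2,7/2)$. By the weak type $(1,1)$ inequality, there are times in $[2,3]$ at which both $k_n$ and its maximal function tend to zero. Rescale once more, so that this time is $t=1$.

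Fix $\gamma>0$, and let $\epsilon_1$ be small enough for Lemma 8.1 to hold for velocities up to $1-\gamma/2$. Put $d(x)=1-\gamma-|x|$. Let $\beta_n\le1/10$ be the largest number such that, at time $1$, every ball $B(x,\beta_nd(x))$ with $|x|<1-\gamma$ has energy at most $\epsilon_1$.

**Step 5** (*Concentration produces a bubble*). Suppose that $\beta_n\to0$ along a subsequence. Then some ball $B(x_n,r_n)$, with $r_n=\beta_nd(x_n)$, has energy exactly $\epsilon_1$. We may assume $x_n\to v$, where $|v|\le1-\gamma$. Rescale around $(1,x_n)$ by $r_n$.

On any bounded set, for large $n$, all balls of radius $1/2$ now have energy at most $\epsilon_1$ at time zero. By the energy inequality, the same holds for the balls of radius $1/4$ at times $|t|<1/8$. By the maximal function bound, $\iota_{(1,v)}F\to0$ and $\mathbf D\phi\to0$ in $L^2_{loc}$, and the potential energy tends to zero in $L^1_{loc}$. Since $\phi$ is bounded in $L^\infty L^4$, we also have $\phi\times\mathbf D\phi\to0$ locally in $L^2L^{4/3}$.

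Lemma 8.1 therefore applies on cylinders which cover the slab $|t|<1/8$, in the coordinates $(t,x-tv)$. At time zero, the transition maps between the local gauges are bounded in $H^2$. As in [Se], their weak limits patch the local limits together. By (Q1), we obtain a smooth Yang–Mills connection $\mathcal Q$ on the Euclidean space orthogonal to $(1,v)$. It has finite energy, and the rescaled fields converge to $L_v\mathcal Q$.

The ball $B_2$ has energy at least $\epsilon_1$ at each time in the slab, and the convergence is strong. So $\mathcal Q$ is not flat. This is a bubble, contrary to our assumption.

**Step 6** (*Otherwise the interior energy vanishes*). Thus $\beta_n$ stays bounded below, for each $\gamma$. Each point of $\{1\}\times B_1$ then has a fixed neighborhood on which Lemma 8.1 applies, in the coordinates $(\log t,x/t)$. Patching as before, we obtain a smooth self-similar limit.

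Since $m=-d\rho^2+\rho^2m_{\mathbb H^4}$, the limit is a Yang–Mills connection on hyperbolic space. By the energy bound, its curvature is square integrable in the coordinates $y=x/t\in B_1$.

Pass to the conformal ball model, in which $|y|=2r/(1+r^2)$. The connection is Yang–Mills for the Euclidean metric. Since $d|y|/dr\approx1-r$, it satisfies the hypothesis of Lemma 8.2. So it is flat.

The convergence of the curvatures is strong. With Step 3 and the energy inequality, this gives
$$\int_{|x|<1-\gamma}\big(T_{00}+|\phi|^2\big)(1,x)\,dx\to0\qquad\text{for each }\gamma>0.\tag{8.5}$$

**Step 7** (*Return to time $t_n$*). Fix a small $a>0$. We estimate $\mathcal E_a(1)$ in the current scale, using (8.1). The region $|x|<1-\gamma$ contributes $o(1)$ by (8.5).

In the remaining shell, the bound on $\mathcal E_{a_n}$ gives $\int(\mathsf n+|\phi|^2)\lesssim\gamma^{1/2}+o(1)$. So the shell contributes at most
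$$Ca^{-1/2}\gamma^{1/2}+C(a+\gamma)^{1/2}+o(1).$$
Letting $\gamma\to0$, we get $\limsup_n\mathcal E_a(1)\lesssim a^{1/2}$.

Finally, apply (8.2) with this $a$, from the current time up to the time corresponding to $t_n$. In the original scale, the shift $a$ becomes a number between $a_n$ and $t_n$. So the error term tends to zero by (8.3), and
$$\limsup_nq(t_n)\lesssim a^{1/2}.$$
Since $a$ is arbitrary, the proof is complete. ∎
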